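\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem*{Thmuncount}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Zero sequences of Bloch functions, and their Lipschitz majorants}
\author{Claude}
\date{Autonomous unpublished manuscript}

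\begin{abstract}
We characterize the zero sequences of Bloch functions in the unit disc. A sequence is of this kind if and only if an explicit recursion on the dyadic arcs does not tend to zero. The recursion involves only the Blaschke sums of the sequence over Whitney boxes. An equivalent condition is the existence of a hyperbolically Lipschitz, logarithmically subharmonic function vanishing on the sequence with the prescribed multiplicities. In particular, every subsequence of a Bloch zero sequence is a Bloch zero sequence. We also prove that radii $r_1\le r_2\le\dots$ are the moduli of a Bloch zero sequence if and only if $(r_1\cdots r_N)^{-1}=O(\sqrt{\log N})$. With independent uniform arguments, the Blaschke condition is almost surely necessary.
\end{abstract}

\maketitle

\section{Introduction and first definitions}

The Blaschke condition describes the zeros of bounded holomorphic functions on the unit disc $\D$. It also describes the zeros in the Hardy spaces and in $BMOA$. It no longer does so in the \emph{Bloch space} $\BB$, which consists of the holomorphic functions on $\D$ with
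\[
\|f\|_{\BB}=|f(0)|+\sup_{z\in\D}(1-|z|^2)|f'(z)|<\infty .
\]
The problem of describing the zeros of Bloch functions goes back to the work of Anderson, Clunie and Pommerenke \cite{ACP}. Girela, Nowak and Waniurski \cite{GNW} showed that the ordered zeros $a_k$ of a Bloch function with $f(0)\ne0$ satisfy
\begin{equation}\label{gnw}
\prod_{k=1}^N\frac1{|a_k|}=O\big(\sqrt{\log N}\big),
\end{equation}
and that they need not satisfy the Blaschke condition. The estimate \eqref{gnw} cannot be improved \cite{Nowak}. As far as we know, no necessary and sufficient condition was available.

Much more is known for Bergman spaces and for growth spaces. Horowitz \cite{Horowitz} proved that subsequences of Bergman zero sequences are zero sequences. Korenblum \cite{Korenblum} and Seip \cite{Seip} obtained geometric conditions, and Luecking \cite{Luecking} obtained a characterization by harmonic functions; see \cite[Chapter 4]{HKZ} and the history in \cite{LZ}. In these spaces the norm imposes a convex constraint on $\log|f|$. The Bloch condition reads $(1-|z|)\,|\nabla\log|f||\lesssim1/|f|$, and it is not convex in $\log|f|$.

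Our approach resembles an idea of Charpentier \cite{Charpentier}. He observed that, for an Orlicz function $\psi$ in the $\Delta^2$--class, the norm of the evaluation at $z$ on the Bergman-Orlicz space $A^\psi$, as a function of $z$, itself satisfies the condition which defines the space. Questions about the space then become pointwise questions about this single majorant. The reason is that the majorant changes only by a bounded factor when $1-|z|$ is replaced by a power of itself. For $\psi(x)=e^x-1$ one finds the space of functions growing at most like $\log\frac e{1-|z|}$, which contains $\BB$.

A similar principle holds for the Bloch functions which vanish on a given sequence. A holomorphic $f$ belongs to $\BB$ exactly when $|f|$ is Lipschitz for the hyperbolic distance. This condition is stable under suprema, so the norm of the evaluation satisfies it too. We will show that any such majorant gives back a Bloch function with exactly the prescribed zeros, and that the existence of a majorant can be decided on the dyadic tree. The insensitivity of the logarithm to powers of $1-|z|$ will then allow us to prove the converse of \eqref{gnw}.

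\medskip
We now give the definitions. Throughout, $Z$ is a sequence without accumulation point in $\D$, whose points are repeated according to their multiplicity. The space $\BB$ is stable under multiplication by polynomials, and under division by $z-a$ when $f(a)=0$. So finitely many points play no role, and \emph{we always assume that $|a|\ge e^{-2\pi}$ for $a\in Z$}. Put
\[
\Phi_Z(z)=\sup\{|f(z)|:\ \|f\|_\BB\le1,\ f\text{ vanishes on }Z\},
\]
where $f$ is required to vanish with at least the prescribed multiplicities. A \emph{Lipschitz majorant} for $Z$ is a function $\Phi:\D\to[0,\infty)$, Lipschitz for the hyperbolic distance, such that $\Phi(0)>0$, $\log\Phi$ is subharmonic, and
\[
\Delta\log\Phi\ge2\pi\sum_{a\in Z}\delta_a .
\]

Let $\DD$ be the set of half-open dyadic arcs of $\T=\R/\Z$, and let $I_+$ and $I_-$ be the halves of $I\in\DD$. The \emph{Whitney box} of $I$ and its \emph{mass} are
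\[
T(I)=\{e^{2\pi i(x+iy)}:\ x\in I,\ |I|/2<y\le|I|\},\qquad m(I)=\sum_{a\in Z\cap T(I)}\log\frac1{|a|}.
\]
We write $I\sim J$ if the closures of $T(I)$ and $T(J)$ meet, and we set
\[
w(I,J)=\frac{|I|\,|J|^2}{\big(|I|+|J|+\dist(I,J)\big)^3}.
\]
Given $R:\DD\to[0,\infty)$, let $\FF R(I)$ be the smallest of the three numbers
\begin{equation}\label{three}
e^{-m(I)/|I|}\sqrt{R(I_+)R(I_-)},\quad 1+\min_{J\sim I}R(J),\quad
1+\Big(\sum_{J\in\DD}w(I,J)\log^+\frac1{R(J)}\Big)^{-1},
\end{equation}
with $1/0=\infty$ and $1/\infty=0$. Starting from the logarithmic growth mentioned above, we define
\[
R_0(I)=1+\log_2\frac1{|I|},\qquad R_{n+1}=\min(R_n,\FF R_n),\qquad R_\infty=\lim_{n\to\infty}R_n .
\]
The first number in \eqref{three} is a discrete Jensen formula, and the second is a discrete Lipschitz condition. The third expresses that a Bloch function cannot be large near a place where it is extremely small.

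We have two main results. The first is Theorem \ref{main}.

\begin{Thmuncount}
The following assertions are equivalent.
\begin{enumerate}
\item $Z$ is the zero sequence of a Bloch function;
\item some Bloch function $f\not\equiv0$ vanishes on $Z$;
\item $Z$ has a Lipschitz majorant;
\item $R_\infty(\T)>0$.
\end{enumerate}
Moreover $\Phi_Z(0)\approx R_\infty(\T)$, with absolute constants.
\end{Thmuncount}

Condition (4) is recursive, but it involves nothing except the masses $m(I)$. The second result (Theorem \ref{moduli}) uses the criterion in both directions to determine what the moduli of the zeros can be.

\begin{Thmuncount}
Let $0<r_1\le r_2\le\dots<1$ with $r_k\to1$.
\begin{enumerate}
\item There are arguments $\theta_k$ such that $(r_ke^{2\pi i\theta_k})$ is a Bloch zero sequence if and only if $(r_1\cdots r_N)^{-1}=O(\sqrt{\log N})$.
\item Let the $\theta_k$ be independent and uniformly distributed on $\T$. If $\sum(1-r_k)=\infty$, then almost surely no Bloch function $f\not\equiv0$ vanishes on $(r_ke^{2\pi i\theta_k})$.
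\end{enumerate}
\end{Thmuncount}

The necessity in (1) is \eqref{gnw}. Assertion (2) contrasts with the Bergman space, which has random zero sequences that violate the Blaschke condition \cite{LeBlanc}.

Some of our tools are borrowed. The way we discard superfluous Riesz mass in Proposition \ref{suff} is that of Horowitz and Luecking \cite{Horowitz,Luecking}. Dyadic models were developed for Bloch functions by Makarov \cite{Makarov}, and for harmonic majorants by Borichev, Nicolau and Thomas \cite{BNT}.

Section 2 compares a subharmonic function with its dyadic means. Section 3 contains the characterization of zero sequences, and Section 4 deals with their moduli.

\begin{Notation}
The hyperbolic distance (of curvature $-1$) is denoted by $d_h$, and $d(I,J)$ is the distance in the graph $(\DD,\sim)$. Area measure is $dA$. In Sections 2 and 3, the letters $C,c$ and the symbols $\lesssim$, $\approx$ refer to positive absolute constants.
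\end{Notation}

\section{Subharmonic functions and their dyadic means}

\subsection{Periodic potentials}

By means of $z\mapsto e^{2\pi iz}$, we regard functions and measures on $\D\setminus\{0\}$ as $1$-periodic objects on the upper half-plane $\HH$. We write $y_z=\im z$. For a dyadic interval $J\subset\R$ of any length, $c_J$ is its center, $\widehat J$ is its parent, and
\[
Q(J)=J\times(0,|J|],\qquad T(J)=J\times(|J|/2,|J|].
\]
For $|J|\le1$ this is a lift of the box defined above. We will use the kernels
\[
G(z,\zeta)=\frac1{2\pi}\log\Big|\frac{z-\bar\zeta}{z-\zeta}\Big|,\qquad
K(z,\zeta)=\frac{y_z}{\pi|z-\bar\zeta|^2},\qquad
\rho(z,\zeta)=\log\frac{|z-\bar\zeta|^2}{y_zy_\zeta}.
\]
The first is the Green function, and the second is the Poisson kernel when $\zeta$ is real. We have $d_h\le\rho$, because $e^\rho=2+2\cosh d_h$. With $s=4y_zy_\zeta/|z-\bar\zeta|^2$ we have $4\pi G=-\log(1-s)$ and $4\pi y_\zeta K=s$. Therefore
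\begin{equation}\label{GK}
G-y_\zeta K\ge0,\qquad\text{and}\qquad G-y_\zeta K\lesssim\frac{y_zy_\zeta^2}{|z-\bar\zeta|^3}\quad\text{if }d_h(z,\zeta)\ge1 .
\end{equation}

Let $b$ be a periodic, locally integrable real function on $\R$. Let $\sigma$ be a periodic positive measure on $\HH$ such that $y\,d\sigma$ has finite mass over one period. To the pair $(b,\sigma)$ we attach the functions
\begin{align*}
u(z)&=\int_\R K(z,x)b(x)\,dx-\int_\HH G(z,\zeta)\,d\sigma(\zeta),\\
\widetilde u(z)&=\int_\R K(z,x)b(x)\,dx-\int_\HH K(z,\zeta)\,y_\zeta\,d\sigma(\zeta),
\end{align*}
so that $u\le\widetilde u$, and the \emph{dyadic means}
\[
U(J)=\frac1{|J|}\Big(\int_Jb\,dx-\int_{Q(J)}y\,d\sigma\Big).
\]
They satisfy
\begin{equation}\label{rec}
t(J):=\frac1{|J|}\int_{T(J)}y\,d\sigma=\frac{U(J_+)+U(J_-)}2-U(J).
\end{equation}
A function which is subharmonic near $\overline\D$ and finite at $0$ lifts to such a function $u$, with $b=u|_\R$ and $\sigma=\Delta u$. This is the Riesz representation. In that case the value at $0$ is at most $U([0,1))$.

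\begin{lemma}\label{parts}
Let $z\in\HH$ and $r_J=|c_J-\bar z|+2|J|$. There are weights $\gamma_z(J)\approx y_z|J|^2r_J^{-3}$, indexed by the dyadic intervals of $\R$ and of sum $1$, with the following property. For every pair $(b,\sigma)$ and every real $v$,
\begin{gather}
\widetilde u(z)\le\sum_J\gamma_z(J)U(J),\label{upper}\\
|\widetilde u(z)-v|+\int_\HH\frac{y_zy_\zeta^2}{|z-\bar\zeta|^3}\,d\sigma(\zeta)\lesssim\sum_J\gamma_z(J)|U(J)-v|.\label{twosided}
\end{gather}
\end{lemma}

\begin{proof}
Put $k_J=y_z/(\pi r_J^2)$ and $\gamma_z(J)=|J|(k_J-k_{\widehat J})$. Since $\frac32|J|\le r_{\widehat J}-r_J\le\frac52|J|$, these weights have the stated size. By telescoping,
\[
\sum_{J'\supset J}\frac{\gamma_z(J')}{|J'|}=k_J,\qquad\sum_{J\ni x}\frac{\gamma_z(J)}{|J|}=K(z,x)\quad(x\in\R).
\]
Integrating the second identity gives $\sum_J\gamma_z(J)=1$. For $\zeta\in T(J)$ we have $r_J-4|J|\le|z-\bar\zeta|\le r_J$ and $|z-\bar\zeta|\ge|J|/2$. Hence $|z-\bar\zeta|\approx r_J$ and $0\le K(z,\zeta)-k_J\lesssim\gamma_z(J)/|J|$. By Fubini's theorem the series $\sum\gamma_z(J)U(J)$ converges absolutely, and
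\[
\sum_J\gamma_z(J)U(J)-\widetilde u(z)=\sum_J\int_{T(J)}\big(K(z,\zeta)-k_J\big)y_\zeta\,d\sigma(\zeta).
\]
The right-hand side is nonnegative, which gives \eqref{upper}. Both this quantity and the integral in \eqref{twosided} are $\lesssim\sum\gamma_z(J)t(J)$. By \eqref{rec}, and since $\gamma_z(J_\pm)\approx\gamma_z(J)$, the last sum is $\lesssim\sum\gamma_z(J)|U(J)-v|$.
\end{proof}

We record two properties of the weights. First, let $\Lambda_J=r_J^2/(y_z|J|)$, which is at least $8$. Comparing the sum with an integral, we get
\begin{equation}\label{moment}
\sum_J\gamma_z(J)\log^2\Lambda_J\lesssim\int_\HH\frac{y_z\,\rho(z,\zeta)^2}{|z-\bar\zeta|^3}\,dA(\zeta)\lesssim1 .
\end{equation}
Indeed, the integral is finite and does not depend on $z$.

Second, let $I\in\DD$, and let $z$ lie within hyperbolic distance $1$ of a lift of $T(I)$. Summing over integer translates gives
\begin{equation}\label{period}
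\sum_{J'\text{ lift of }J}\gamma_z(J')\approx w(I,J)\quad(J\in\DD),\qquad\sum_{|J'|>1}\gamma_z(J')\lesssim w(I,\T).
\end{equation}
We also have $d(I,J)\lesssim\log\Lambda_{J'}$ for every lift $J'$ of $J$. Therefore
\begin{equation}\label{wmoment}
\sum_{J\in\DD}w(I,J)\big(1+d(I,J)\big)^2\lesssim1 .
\end{equation}

\subsection{An oscillation estimate}

The next lemma turns a one-sided bound for $u$ into a two-sided bound for its dyadic means.

\begin{lemma}\label{key}
Let $u$ be the lift of a function subharmonic near $\overline\D$ and finite at $0$. Let $z\in\HH$ and $L>0$, and assume that $u(\zeta)\le u(z)+L\rho(z,\zeta)$ for all $\zeta\in\HH$. Then
\[
\sum_J\gamma_z(J)|U(J)-u(z)|\lesssim L .
\]
\end{lemma}

\begin{proof}
We may assume that $u(z)=0$ and $L=1$. Consider the measure $y_z^2|z-\bar\zeta|^{-4}dA(\zeta)$. Up to a constant, it is the image of area measure on $\D$ under a M\"obius map sending $0$ to $z$. So the integral of $u$ against it is nonnegative. The integral of $u^+$ is $\lesssim1$ because $u\le\rho(z,\cdot)$, and hence so is the integral of $|u|$. As $|z-\bar\zeta|\le r_J$ on $Q(J)$, we obtain
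\begin{equation}\label{L1}
\int_{Q(J)}|u|\,dA\lesssim|J|^2\Lambda_J^2 .
\end{equation}

Fix $J=[x_0,x_0+|J|)$ and put $\varepsilon=\Lambda_J^{-2}\le1/64$. Let $h(x)=|J|\sin^2(\pi(x-x_0)/|J|)$ on $J$, and $h=0$ elsewhere. Choose a smooth function $0\le\eta\le1$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Set
\[
\chi(x+iy)=\min\big(y,\varepsilon h(x)\big)\,\eta(y/|J|).
\]
Then $0\le\chi\le y\mathbf 1_{Q(J)}$. In $\HH$, the distribution $-\Delta\chi$ is the sum of two terms:
\begin{itemize}
\item the measure $(1+\varepsilon^2h'^2)\,dx\le2\,dx$ on the curve $y=\varepsilon h(x)$, $x\in J$;
\item a function supported in $Q(J)$ and bounded by $C\varepsilon/|J|$.
\end{itemize}
On the real line, $\chi=0$ and $\partial_y\chi=\mathbf 1_J$ almost everywhere. Apply Green's formula to smooth subharmonic functions decreasing to $u$. In the limit we get
\[
|J|U(J)\le\int_Jb\,dx-\int_\HH\chi\,d\sigma=\int_\HH u\,d(-\Delta\chi).
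\]
On the curve, $u\le\rho(z,\cdot)\le\log(\Lambda_J^3|J|/h)$. Together with \eqref{L1}, this yields
\[
|J|U(J)\le2\int_J\log\frac{\Lambda_J^3|J|}{h(x)}\,dx+C|J|\lesssim|J|\log\Lambda_J .
\]
By \eqref{moment}, $\sum\gamma_z(J)U(J)^+\lesssim1$. On the other hand, \eqref{upper} gives $\sum\gamma_z(J)U(J)\ge\widetilde u(z)\ge u(z)=0$. The lemma follows.
\end{proof}

\section{Application to zero sequences}

\subsection{Preliminary results on the recursion}

We call $R:\DD\to[0,\infty)$ a \emph{subsolution} if $R\le R_0$ and $R\le\FF R$. The operator $\FF$ is nondecreasing in $R$ and nonincreasing in $m$. Suppose that $R^k\to R$ and $m^k\to m$ pointwise, and let $\FF^k$ be the operator attached to $m^k$. Fatou's lemma gives
\begin{equation}\label{usc}
\limsup_{k}\FF^kR^k\le\FF R .
\end{equation}
It follows that $R_\infty$ is a subsolution. By induction on $n$, every subsolution is at most $R_n$. So \emph{$R_\infty$ is the largest subsolution}.

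\begin{lemma}\label{sub}
Let $R$ be a subsolution with $R(\T)>0$.
\begin{enumerate}
\item $R>0$ everywhere, and $|R(I)-R(J)|\le d(I,J)$ for all $I,J$.
\item If $T(I)$ contains a point of $Z$, then $R(I)<1$.
\item If $R(I)\ge2$, then $\displaystyle\sum_{J\in\DD}w(I,J)\Big|\log\frac{R(J)}{R(I)}\Big|\lesssim\frac1{R(I)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) comes from the first two numbers in \eqref{three}. If $T(I)$ contains a point of $Z$, then $m(I)\ge\pi|I|$. Hence $e^\pi R(I)\le\max R(I_\pm)\le1+R(I)$, which gives (2).

For (3), put $R^*=\max(R,1)$ and $d=d(I,J)$. We have
\[
\Big|\log\frac{R(J)}{R(I)}\Big|\le\Big|\log\frac{R^*(J)}{R(I)}\Big|+\log^+\frac1{R(J)} .
\]
If $d\le R(I)/2$, the first term on the right is at most $2d/R(I)$. Otherwise it is at most $\log(R(I)+d)\le3d\le6d^2/R(I)$. By \eqref{wmoment}, these terms contribute $\lesssim1/R(I)$. By the third number in \eqref{three}, the second terms contribute at most $1/(R(I)-1)\le2/R(I)$.
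\end{proof}

\subsection{From majorants to subsolutions}

\begin{proposition}\label{nec}
Let $\Phi$ be a Lipschitz majorant for $Z$, with $\Phi(0)\le1$ and Lipschitz constant at most $1$. Then $R_\infty(\T)\gtrsim\Phi(0)$.
\end{proposition}

\begin{proof}
For $\varepsilon>0$, put $\Psi(z)=\Phi(e^{2\pi i(z+i\varepsilon)})$. By the Schwarz--Pick lemma, $\Psi$ is $1$-Lipschitz on $\HH$. Let $U$ denote the dyadic means of $u=\log\Psi$, and let $m^\varepsilon$ denote the masses of the dilated sequence $e^{2\pi\varepsilon}Z$. By \eqref{rec},
\begin{equation}\label{jensen}
U(I)\le\frac{U(I_+)+U(I_-)}2-\frac{m^\varepsilon(I)}{|I|},\qquad\text{and}\qquad U(\T)\ge\log\Phi(0).
\end{equation}
Let $M(I)$ be the maximum of $\Psi$ on the closure of $T(I)$. Since $\Phi(0)\le1$, we have $M(I)\lesssim R_0(I)$.

Assume first that $M(I)\ge1$, and let $z$ be a point where this maximum is attained. For every $\zeta\in\HH$,
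\[
u(\zeta)-u(z)\le\log\Big(1+\frac{d_h(z,\zeta)}{M(I)}\Big)\le\frac{\rho(z,\zeta)}{M(I)} .
\]
Lemma \ref{key} and \eqref{period} give
\begin{equation}\label{large}
\sum_{J\in\DD}w(I,J)|U(J)-\log M(I)|\lesssim\frac1{M(I)} .
\end{equation}
As $w(I,J)\approx1$ for $J\sim I$, we get in particular
\begin{equation}\label{near}
|e^{U(J)}-M(I)|\lesssim1\qquad(J\sim I).
\end{equation}

Assume now that $M(I)<1$. We claim that $U(I)\le C$. Let $I_k$ be the maximal dyadic subarcs of $I$ with $M(I_k)\ge1$. The parent of $I_k$ has $M<1$, and $\Psi$ is Lipschitz. So $M(I_k)\le C$, and $U(I_k)\le C$ by \eqref{near}. On $I\setminus\bigcup I_k$ we have $u\le0$, by continuity of $\Psi$. The definition of $U$ now gives
\[
|I|U(I)\le\sum_k|I_k|U(I_k)+\int_{I\setminus\bigcup I_k}u\,dx\le C|I| ,
\]
which proves the claim.

Set $R^\varepsilon=ce^U$, where $c$ is a small absolute constant. We check that $R^\varepsilon$ is a subsolution for the masses $m^\varepsilon$. In both cases above $e^{U(I)}\le M(I)+C$, so $R^\varepsilon\le R_0$. The first bound in \eqref{three} is \eqref{jensen}. The other two are trivial when $R^\varepsilon(I)\le1$, so suppose that $R^\varepsilon(I)>1$. By the claim, $M(I)\ge1$ if $c$ is small. The second bound then follows from \eqref{near}. For the third, \eqref{large} and \eqref{near} give
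\[
\sum_Jw(I,J)\log^+\frac1{R^\varepsilon(J)}\le\sum_Jw(I,J)|U(J)-U(I)|\le Ce^{-U(I)}\le\frac1{R^\varepsilon(I)} .
\]

Finally, $m^\varepsilon\to m$ pointwise as $\varepsilon\to0$, because the boxes are closed at the top and open at the bottom. Along a subsequence, $R^\varepsilon$ converges pointwise. By \eqref{usc} the limit is a subsolution, and its value at $\T$ is at least $c\,\Phi(0)$.
\end{proof}

\subsection{From subsolutions to Bloch functions}

\begin{proposition}\label{suff}
Let $R$ be a subsolution with $R(\T)>0$. There is a Bloch function $f$ whose zero sequence is exactly $Z$, with $|f(0)|=R(\T)$ and $\|f\|_\BB\lesssim1$.
\end{proposition}

\begin{proof}
Put $U=\log R$. For $J\in\DD$, the number
\[
p(J)=\frac{U(J_+)+U(J_-)}2-U(J)-\frac{m(J)}{|J|}
\]
is nonnegative. Fix $n\ge1$, and let $Z_n$ be the part of $Z$ which lies in the boxes $T(J)$ with $|J|>2^{-n}$. Define the periodic objects
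\[
b=\sum_{|J|=2^{-n}}U(J)\mathbf 1_J,\qquad\nu=2\pi\sum_{a\in Z_n}\delta_a,\qquad\tau=\sum_{2^{-n}<|J|\le1}p(J)\,\delta_{c_J+i|J|},
\]
where the sums run over all lifts. Let $U_n$ and $\widetilde u$ be attached to the pair $(b,\nu+\tau)$. By \eqref{rec}, $U_n(J)=U(J)$ when $2^{-n}\le|J|\le1$. For $|J|>1$ we have $U_n(J)=U(\T)$. On the descendants of an interval $J$ of length $2^{-n}$, the function $U_n$ equals $U(J)$.

We now replace the Green potential of $\tau$ by a harmonic function. Set
\[
v(z)=\int_\R K(z,x)b(x)\,dx-\int_\HH G(z,\zeta)\,d\nu(\zeta)-\int_\HH\frac{y_\zeta(y_z+y_\zeta)}{\pi|z-\bar\zeta|^2}\,d\tau(\zeta).
\]
The middle term is the logarithm of the modulus of the Blaschke product of $Z_n$. The other two terms are periodic, harmonic in $\HH$, and bounded as $y_z\to\infty$. Hence $v=\log|F|$, where $F(z)=f_n(e^{2\pi iz})$ and $f_n$ is holomorphic in $\D$ with zero sequence $Z_n$. Letting $y_z\to\infty$, we find
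\[
\log|f_n(0)|=\int_0^1b\,dx-\int_{Q([0,1))}y\,d(\nu+\tau)=U(\T).
\]
We can also write $v=\widetilde u-E_1-E_2$, with the nonnegative functions
\[
E_1(z)=\int_\HH(G-y_\zeta K)(z,\zeta)\,d\nu(\zeta),\qquad E_2(z)=\int_\HH\frac{y_\zeta^2}{\pi|z-\bar\zeta|^2}\,d\tau(\zeta).
\]

Let $z_0\in T(I)$ with $2^{-n}\le|I|\le1$, and let $D$ be the Euclidean disc of center $z_0$ and radius $y_{z_0}/2$. All points $z\in D$ satisfy $d_h(z,z_0)<1$. For such $z$ and for $|J|=2^{-n}$, we have $r_{J'}\approx r_J$ whenever $J'\subset J$. Hence $\sum_{J'\subset J}\gamma_z(J')\lesssim\gamma_z(J)$. With \eqref{period}, this shows that for every function $\phi\ge0$,
\begin{equation}\label{trunc}
\sum_J\gamma_z(J)\phi(U_n(J))\lesssim\sum_{J\in\DD}w(I,J)\phi(U(J)),\qquad z\in D.
\end{equation}
By \eqref{upper} and the convexity of the exponential, $|F(z)|\le\sum\gamma_z(J)e^{U_n(J)}$. Apply \eqref{trunc} with $\phi(s)=|e^s-R(I)|$. Using Lemma \ref{sub} (1) and \eqref{wmoment}, we get
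\begin{equation}\label{size}
|F|\le R(I)+C\quad\text{on }D.
\end{equation}

We claim that $y_{z_0}|F'(z_0)|\lesssim1$. Let $C_0\ge2$ be a large absolute constant. If $R(I)\le C_0$, the claim follows from \eqref{size} and the Cauchy estimate. Suppose that $R(I)>C_0$. By Lemma \ref{sub} (1) and (2), no point of $Z$ lies within hyperbolic distance $2$ of $z_0$. By \eqref{twosided}, \eqref{trunc} and Lemma \ref{sub} (3),
\[
|\widetilde u(z)-U(I)|+\int_\HH\frac{y_zy_\zeta^2}{|z-\bar\zeta|^3}\,d(\nu+\tau)(\zeta)\lesssim\frac1{R(I)},\qquad z\in D.
\]
Up to a constant, this integral dominates $E_1(z)$, by \eqref{GK}. It also dominates $y_z|\nabla E_2(z)|$. So the oscillation of $v$ on $D$ is $\lesssim1/R(I)$. As $v$ is harmonic on $D$, we get $y_{z_0}|\nabla v(z_0)|\lesssim1/R(I)$. Since $|F'|=|F|\,|\nabla v|$, the claim follows from \eqref{size}.

By \eqref{size} for $I=\T$ and the maximum principle, $|f_n|\lesssim1$ on $\{|z|\le e^{-\pi}\}$. Together with the claim, this shows that $(1-|z|^2)|f_n'(z)|\lesssim1$ on discs which exhaust $\D$ as $n\to\infty$. A subsequence of $(f_n)$ therefore converges locally uniformly to a function $f$ with $\|f\|_\BB\lesssim1$ and $|f(0)|=R(\T)>0$. By Hurwitz's theorem, the zero sequence of $f$ is $Z$.
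\end{proof}

\subsection{The characterization}

\begin{theorem}\label{main}
The following assertions are equivalent.
\begin{enumerate}
\item $Z$ is the zero sequence of a Bloch function;
\item some Bloch function $f\not\equiv0$ vanishes on $Z$;
\item $Z$ has a Lipschitz majorant;
\item $R_\infty(\T)>0$.
\end{enumerate}
Moreover $\Phi_Z(0)\approx R_\infty(\T)$.
\end{theorem}

\begin{proof}
Clearly (1) implies (2). Assume (2). Dividing $f$ by a power of $z$, we see that $\Phi_Z(0)>0$. The function $\Phi_Z$ is $1$-Lipschitz, as a supremum of $1$-Lipschitz functions, and $\Phi_Z(0)\le1$. Being continuous and a supremum of moduli of holomorphic functions, it has a subharmonic logarithm. Near a point $a$ of multiplicity $k$ in $Z$, we have $\Phi_Z(z)=O(|z-a|^k)$. So $\Delta\log\Phi_Z$ has mass at least $2\pi k$ at $a$. Thus $\Phi_Z$ is a Lipschitz majorant, and (3) holds.

Proposition \ref{nec}, applied to a small multiple of the majorant, gives (3) $\Rightarrow$ (4). Applied to $\Phi_Z$, it gives $\Phi_Z(0)\lesssim R_\infty(\T)$. Proposition \ref{suff}, applied to $R_\infty$, gives (4) $\Rightarrow$ (1) and the reverse estimate.
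\end{proof}

Since $R_\infty$ is nonincreasing in $m$, we obtain the following analogue of Horowitz's theorem.

\begin{corollary}\label{dom}
Let $Z$ be a Bloch zero sequence. If the mass of $Z'$ is at most that of $Z$ in every Whitney box, then $Z'$ is a Bloch zero sequence. This applies to every subsequence of $Z$, and to every sequence obtained by rotating the points of $Z$ independently within their boxes.
\end{corollary}

\begin{remark}
Suppose that $R_\infty(\T)>0$, and let $\mathcal P$ be a finite partition of $\T$ into dyadic arcs. Let $\mathcal T$ be the set of dyadic arcs which strictly contain a member of $\mathcal P$. Iterating the first bound in \eqref{three} gives an inequality of Korenblum's type:
\begin{equation}\label{kor}
\log R_\infty(\T)+\sum_{J\in\mathcal T}m(J)\le\sum_{I\in\mathcal P}|I|\log R_\infty(I).
\end{equation}
By Lemma \ref{sub}, $R_\infty(I)\le1+d(I,J)$ whenever $T(J)$ contains a point of $Z$. So the weight on the right-hand side depends on the sequence itself.
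\end{remark}

\section{Some conditions on the moduli of the zeros}

\begin{theorem}\label{moduli}
Let $0<r_1\le r_2\le\dots<1$ with $r_k\to1$.
\begin{enumerate}
\item There are arguments $\theta_k$ such that $(r_ke^{2\pi i\theta_k})$ is a Bloch zero sequence if and only if $(r_1\cdots r_N)^{-1}=O(\sqrt{\log N})$.
\item Let the $\theta_k$ be independent and uniformly distributed on $\T$. If $\sum(1-r_k)=\infty$, then almost surely no Bloch function $f\not\equiv0$ vanishes on $(r_ke^{2\pi i\theta_k})$.
\end{enumerate}
\end{theorem}

For (1), we will build a Lipschitz majorant from a classical zero-free Bloch function. Let $\Omega=\C\setminus(\Z+i\Z)$, and let $g:\D\to\Omega$ be a universal covering map. Denote by $\lambda$ the hyperbolic density of $\Omega$, so that
\[
\lambda(g)|g'|=\lambda_\D,\qquad\text{where }\lambda_\D(z)=\frac2{1-|z|^2}.
\]
The function $\lambda$ is doubly periodic and tends to $\infty$ at the punctures. It is therefore bounded below, and $g\in\BB$.

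We use the standard description of a cusp; see for instance \cite[Chapter 3]{Hubbard}. For every large enough $\kappa$, there are a small neighborhood $V$ of $0$ and a conformal map $q$, defined near $\overline V$, with the following properties. We have $q(0)=0$, $q(V)=\D$, and
\begin{equation}\label{cusp}
\lambda=\frac{|q'|}{|q|\,(\kappa+\log(1/|q|))}\quad\text{on }V\setminus\{0\}.
\end{equation}
The set $g^{-1}(V)$ is a locally finite union of horodiscs with disjoint closures in $\D$, namely
\[
H_i=\{\beta_iP_i>1\},\qquad P_i(z)=\frac{1-|z|^2}{|\xi_i-z|^2},\quad|\xi_i|=1,\quad\beta_i>0,
\]
and
\begin{equation}\label{horo}
\log|q\circ g|=\kappa(1-\beta_iP_i)\quad\text{on }H_i .
\end{equation}
We fix $\kappa\ge4$ so large that $V\subset\{|w|<1/2\}$ and $g(0)\notin\overline V$. Then $\beta_i<1$. The diameter of $H_i$ is $2\beta_i/(1+\beta_i)$, so disjointness gives $\sum\beta_i^2<\infty$. We number the horodiscs so that $\beta_1\ge\beta_2\ge\cdots$. From now on, constants may depend on these choices.

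\begin{lemma}\label{count}
For small $s>0$, we have $\displaystyle\sum_{\beta_i\ge s}\kappa\beta_i\ge\frac12\log\log\frac1s-C$.
\end{lemma}

\begin{proof}
By \eqref{horo}, on all of $\D$ we have
\[
\log^+|g|\le C+\log|g|+\kappa\sum_i(\beta_iP_i-1)^+ .
\]
Take the mean over the circle $|z|=r$. The functions $\log|g|$ and $P_i$ are harmonic, $P_i(0)=1$, and $H_i$ meets the circle only if $\beta_i>(1-r)/2$. So it is enough to prove, for $n=\log\frac1{1-r^2}$ large, that
\begin{equation}\label{mean}
\int_0^1\log^+|g(re^{2\pi ix})|\,dx\ge\frac12\log n-C .
\end{equation}

Let $\delta$ be a positive, smooth, doubly periodic function on $\Omega$ which, near each puncture, equals the distance to that puncture. Then $\Delta\log\delta$ is bounded on $\Omega$. By \eqref{cusp}, $\lambda\delta\le C$ and $|\nabla\log(\lambda\delta)|\le C\lambda$. Since $g'$ does not vanish, the function
\[
X=\log|g'|-\log\delta(g)=\log\lambda_\D-\log(\lambda\delta)(g)
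\]
satisfies
\[
X\ge\log\lambda_\D-C,\qquad\Delta X\le C|g'|^2,\qquad|\nabla X|\le C\lambda_\D .
\]

Let $B$ be a planar Brownian motion started at $0$, and let $S$ be its exit time from $\{|z|<r\}$. By L\'evy's theorem on conformal invariance \cite[Chapter V]{RY}, $g(B_t)=W_{\vartheta(t)}$ for $t\le S$. Here $W$ is a planar Brownian motion started at $g(0)$, $\vartheta(t)=\int_0^t|g'(B_s)|^2ds$, and $\Theta=\vartheta(S)$ is a stopping time for $W$. It\^o's formula gives
\[
n-C\le X(B_S)\le X(0)+M+C\Theta,\qquad\E M^2\le C\,\E\int_0^S\lambda_\D(B_s)^2ds=2Cn .
\]
The last equality holds because $\Delta\log\lambda_\D=\lambda_\D^2$. By Chebyshev's inequality, $\P(\Theta<cn)\le C/n$ for a small constant $c>0$.

The process $\log^+|W|$ is a submartingale, and it is bounded up to time $\Theta$. Hence, by optional stopping and the Cauchy--Schwarz inequality,
\begin{align*}
\E\log^+|W_\Theta|&\ge\E\log^+|W_{\min(\Theta,cn)}|\\
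&\ge\E\log^+|W_{cn}|-\P(\Theta<cn)^{1/2}\,\big\|\log^+|W_{cn}|\big\|_{L^2}\\
&\ge\frac12\log n-C-\frac{C\log n}{\sqrt n} .
\end{align*}
As $W_\Theta=g(B_S)$, this is \eqref{mean}.
\end{proof}

By \eqref{horo}, $g$ behaves in $H_i$ like a singular inner function of mass $\kappa\beta_i$. The next lemma exchanges almost all of this mass for zeros.

\begin{lemma}\label{glue}
For each $i$, let $A_i$ be a finite sequence on the radius $(0,\xi_i)$ such that
\[
\log\frac1{|a|}\le\beta_i^2\quad(a\in A_i),\qquad\sum_{a\in A_i}\log\frac1{|a|}\le\kappa\beta_i\Big(1-\frac{\beta_i}2\Big).
\]
Then $\bigcup_iA_i$ is a Bloch zero sequence.
\end{lemma}

\begin{proof}
Fix $i$. Let $\zeta$ be the M\"obius map of $\D$ onto $\HH$ with $\im\zeta=\beta_iP_i$ and $\zeta(0)=i\beta_i$. It sends $H_i$ to $\{\im\zeta>1\}$. A point $a\in A_i$, with $\ell=\log(1/|a|)$, is sent to $iY_a$, where
\[
Y_a=\beta_i\frac{1+|a|}{1-|a|}\ge\frac{2\beta_i}\ell>1 .
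\]
Let $B_i$ be the Blaschke product of the half-plane $\{\im\zeta>1\}$ with zeros $iY_a$. On the closure of this half-plane,
\[
|B_i'|\le\sum_{a\in A_i}\frac2{Y_a-1}\le\sum_{a\in A_i}\frac{\log(1/|a|)}{\beta_i(1-\beta_i/2)}\le\kappa .
\]
Define
\[
\Phi=\Big|\frac g{q\circ g}\Big|\,|B_i\circ\zeta|\ \text{ on each }H_i,\qquad\Phi=|g|\ \text{ elsewhere}.
\]
This function is continuous, and $\Phi(0)=|g(0)|>0$. On $H_i$ we have
\[
\log\Phi-\log|g|=\log|B_i|+\kappa(\im\zeta-1).
\]
The right-hand side vanishes on the line $\im\zeta=1$, where its inner normal derivative is $\kappa-|B_i'|\ge0$. So its extension by zero is subharmonic. Hence $\log\Phi$ is subharmonic, with Riesz mass $2\pi$ at each point of $\bigcup A_i$, counted with multiplicity.

It remains to check that $\Phi$ is Lipschitz. The function $w/q(w)$ is holomorphic near $\overline V$, and $g\in\BB$. So $g/(q\circ g)$ is bounded and has bounded hyperbolic gradient on $\bigcup H_i$. Next, $\im\zeta\,|B_i'(\zeta)|$ is at most $2\kappa$ when $1\le\im\zeta\le2$. It is at most $1$ when $\im\zeta\ge2$, by the Schwarz--Pick lemma. Thus $\Phi$ is a Lipschitz majorant, and Theorem \ref{main} applies.
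\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli} (1)]
The necessity is \eqref{gnw}. It follows from Jensen's formula on the circle of radius $r=1-1/N$, on which the $L^2$ mean of a Bloch function is $O(\sqrt{\log N})$.

For the converse, put $\ell_k=\log(1/r_k)$. If $\sum\ell_k<\infty$, a Blaschke product does the job, so we assume that the series diverges. For large $N$, the hypothesis reads $\ell_1+\dots+\ell_N\le\frac12\log\log N+C$. Since $(\ell_k)$ is nonincreasing, it gives $\ell_N\le N^{-1/2}$ for large $N$. Therefore, for large $N$,
\begin{equation}\label{demand}
\ell_1+\dots+\ell_N\le\frac12\log\log\frac1{\ell_N}+C_1 .
\end{equation}
Set $\mu_i=\kappa\beta_i(1-\beta_i/2)-\beta_i^2$. These numbers are positive, and $\sum(\kappa\beta_i-\mu_i)<\infty$. Apply Lemma \ref{count} with $s=\sqrt\ell$. Passing from $\ell$ to $\sqrt\ell$ changes $\log\log(1/\ell)$ only by a constant; this is the $\Delta^2$ property used in \cite{Charpentier}. We get, for small $\ell$,
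\begin{equation}\label{supply}
\sum_{\beta_i^2\ge\ell}\mu_i\ge\frac12\log\log\frac1\ell-C_2 .
\end{equation}

Choose $k_0$ so large that $\ell_1+\dots+\ell_{k_0}\ge C_1+C_2$, and that \eqref{demand} and \eqref{supply} hold for $N=k$ and $\ell=\ell_k$ whenever $k>k_0$. For $k>k_0$, put $s_k=\ell_{k_0+1}+\dots+\ell_k$. Then
\[
s_k\le\sum_{\beta_i^2\ge\ell_k}\mu_i .
\]
Let $i$ be the index such that $\mu_1+\dots+\mu_{i-1}<s_k\le\mu_1+\dots+\mu_i$, and put the point $r_k\xi_i$ in $A_i$. As $(\beta_i)$ is nonincreasing, the last display shows that $\ell_k\le\beta_i^2$. Each $A_i$ is finite, because $s_k\to\infty$. The numbers $\ell_k$ assigned to $A_i$ add up to at most $\mu_i+\beta_i^2$. So Lemma \ref{glue} applies. The first $k_0$ points are then added by multiplying by a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli} (2)]
We discard the points of modulus less than $e^{-2\pi}$. Say that a point is of \emph{generation} $j$ if it lies in a box $T(J)$ with $|J|=2^{-j}$. Let $N_j$ be the number of such points, and put $\varepsilon_j=2^{-j}N_j$. These numbers are not random, and $\sum\varepsilon_j=\infty$.

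For $x\in\T$, let $D_j(x)$ be the least $d\in\{0,\dots,j\}$ such that the dyadic arc of length $2^{d-j}$ containing $x$ contains the argument of a point of generation $j$. If $N_j=0$, put $D_j(x)=\infty$. The number $D_j(x)$ depends only on the arc $I$ of length $2^{-j}$ containing $x$. On the event $R_\infty(\T)>0$, Lemma \ref{sub} gives
\begin{equation}\label{RD}
\log R_\infty(I)\le\log(1+2D_j(x))\le\Xi_j(x),\qquad\text{where }\Xi_j=2^{D_j}.
\end{equation}
For fixed $x$ the variables $\Xi_j(x)$ are independent, and their laws do not depend on $x$. Moreover $\P(D_j>d)\le\exp(-2^d\varepsilon_j)$ for every integer $d\ge0$. Hence $\P(\Xi_j>s)\le e^{-s\varepsilon_j/2}$ for $s\ge1$.

Given $n$, let $n'\ge n$ be the first index with $\varepsilon_n+\dots+\varepsilon_{n'}\ge1$. We use the classical backward induction of optimal stopping. Put $v_{n'+1}=\infty$ and $v_j=\E\min(\Xi_j,v_{j+1})$ for $n\le j\le n'$. Then
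\[
v_j-1\le\int_0^{v_{j+1}-1}e^{-s\varepsilon_j/2}\,ds .
\]
Since $1-e^{-t}\le t/(1+t/2)$ for $t\ge0$, it follows that
\[
\frac1{v_j-1}\ge\frac1{v_{j+1}-1}+\frac{\varepsilon_j}4 .
\]
Summing these inequalities gives $v_n\le5$.

For each $x$, stop at the first $j=j(x)\ge n$ such that $\Xi_j(x)\le v_{j+1}$. The arcs of length $2^{-j(x)}$ containing $x$ form a finite dyadic partition of $\T$. By independence, the nonnegative variable $Y_n=\int_\T\Xi_{j(x)}(x)\,dx$ has mean $v_n\le5$. On the event $R_\infty(\T)>0$, \eqref{kor} and \eqref{RD} give
\[
\log R_\infty(\T)+\pi\sum_{j<n}\varepsilon_j\le Y_n\qquad\text{for all }n,
\]
so that $Y_n\to\infty$. But $\liminf Y_n<\infty$ almost surely, by Fatou's lemma. Hence $R_\infty(\T)=0$ almost surely, and Theorem \ref{main} concludes the proof.
\end{proof}

We close with three questions which we have not addressed.
\begin{enumerate}
\item Can the recursion be replaced by a family of inequalities like \eqref{kor}, with a weight given in closed form?
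\item Which sequences are zero sequences for the little Bloch space?
\item Membership in the Dirichlet space is also a condition on $|\nabla|f||$. Does a recursion of the same kind describe its zero sequences? See \cite{BEK} for recent work on that problem.
\end{enumerate}

\end{document}
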